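\documentclass[10pt]{amsart}

\title{S-duality for twisted Vafa-Witten invariants of all simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\renewcommand{\t}{\mathfrak{t}}
\newcommand{\db}{\bar\partial}
\newcommand{\VW}{\mathrm{VW}}
\newcommand{\MQ}{\mathrm{MQ}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spe}{sp}
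\DeclareMathOperator{\tr}{tr}

\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\numberwithin{equation}{section}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
We prove S-duality for the Vafa-Witten equations on any projective surface and for any simple gauge group, when the Higgs field has a pole along a sufficiently ample curve. After a generic perturbation, the equations have finitely many solutions of each topological type, and their signed count is a deformation invariant. No compactification and no stability condition is needed. The generating series for Langlands dual groups are exchanged by $\tau\mapsto-1/(n_\g\tau)$. The proof combines an integral duality for cameral surfaces with a bound on the locus of singular cameral surfaces, which removes all boundary terms from a Kudla-Millson integral.
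\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The equations}
Let $S$ be a connected smooth projective surface over $\CC$, and let $G$ be a simple complex algebraic group of adjoint type. We will write $\g$ for its Lie algebra, $\t$ for the Lie algebra of a maximal torus $T$, and $W$ for the Weyl group. Let $\ell$ be the rank, $h$ the Coxeter number, and $n_\g\in\{1,2,3\}$ the ratio of the squared lengths of long and short roots. Normalise the invariant form $(\ ,\ )$ so that short coroots have square $2$. Choose basic invariant polynomials $\chi_1,\ldots,\chi_\ell$ of degrees $d_1,\ldots,d_\ell$, with gradients $\nabla\chi_i\colon\g\to\g$.

Fix a line bundle $L$ on $S$. We will consider triples $(E,\db,\phi)$, where $E$ is a smooth principal $G$-bundle, $\db$ is a $(0,1)$-connection, and $\phi$ is a section of $\ad E\otimes L$. For $L=K_S$, the equations
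\begin{equation}\label{EqVW}
\db\phi=0\,,\qquad F^{0,2}=0
\end{equation}
are the holomorphic form of the Vafa-Witten equations \cite{VW,TT}. For $L=K_S(D)$, they are the same equations with a pole along the curve $D$. A general $L$ also appears as the choice of twist in the $\mathcal N=2^*$ theory \cite{MM}.

\begin{definition}
We call $L$ \emph{positive} if $L$ and $L\otimes K_S^{-1}\otimes\O_S(-2)$ are very ample, for some very ample line bundle $\O_S(1)$.
\end{definition}

Every sufficiently high power of an ample line bundle is positive.

Write $\Pi=\pi_1(G)$. A bundle $E$ has a 't Hooft class $w(E)\in H^2(S,\Pi)$ and an instanton number $k(E)\in\QQ$, normalised to be $-\frac12\int_S(c_1,c_1)$ for $T$-bundles. Let $E_0$ be induced from $L$ by the half sum of the positive coroots. This is the bundle underlying the Hitchin section. We define the \emph{flux} and the \emph{charge} of $E$ by
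\[\mu=w(E)-w(E_0)\,,\qquad n=k(E)-k(E_0)\,.\]

\subsection{S-duality}
Let $G^\vee$ be the adjoint group with the dual root system, and write $\Pi^\vee=\pi_1(G^\vee)$. Poincar\'e duality gives a perfect pairing
\[H^2(S,\Pi)\times H^2(S,\Pi^\vee)\to\QQ/\ZZ\,.\]
S-duality predicts that the generating series which count solutions for $G$ and for $G^\vee$ are related by $\tau\mapsto-1/(n_\g\tau)$, together with a Fourier transform in the flux. See \cite{VW}, and \cite{Wu} for groups that are not simply laced.

In type $A$, Tanaka and Thomas have defined such counts by compactifying with torsion-free sheaves and localising a virtual class \cite{TT,TT2}. For $p_g(S)>0$, Laarakker has expressed their vertical part in terms of universal series \cite{L}, and these have been determined in rank two in \cite{AKL}. In this approach, modularity has to be read off from an explicit formula. Moreover, it relies on a compactification that is special to type $A$. We will count smooth solutions directly, and derive S-duality without computing the counts.

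\subsection{Counting solutions}
Assume that $L$ is positive. We will write
\[B=\bigoplus_iH^0(S,L^{d_i})\,,\qquad V=\bigoplus_iH^2(S,L^{1-d_i})\,,\]
and $N_i=h^2(L^{1-d_i})$, $N=\sum_i N_i$. Elements of $V$ will be represented by harmonic $(0,2)$-forms. The solutions of \eqref{EqVW} map to the Hitchin base $B$, equivariantly for the scaling action of $\CC^*$, and the image has expected codimension $N$. An equivariant cycle of this codimension is measured by intersecting it with an equivariant map from $\CC^{N+1}\setminus0$.

\begin{definition}
A \emph{test map} is a polynomial map $f\colon\CC^{N+1}\to B$ with $f_i(tu)=t^{d_i}f_i(u)$. A \emph{perturbation} is a smooth map $\sigma\colon\CC^{N+1}\setminus0\to V$ with $\sigma_i(tu)=t^{1-d_i}\sigma_i(u)$ for $t\in\CC^*$. A \emph{solution} is a tuple $(u,E,\db,\phi)$ with $u\neq0$ and
\begin{equation}\label{EqPerturbed}
\db\phi=0\,,\qquad\frac{\sqrt{-1}}{2\pi}F^{0,2}=\sum_i\sigma_i(u)\nabla\chi_i(\phi)\,,\qquad\chi_i(\phi)=f_i(u)\,,
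\end{equation}
up to isomorphism and the scaling $(u,\phi)\mapsto(tu,t\phi)$.
\end{definition}

For generic data, we will identify the solutions with the transverse zeros of a smooth section of a complex vector bundle on a complex manifold. In particular, each of them has a sign.

\subsection{Results}
In the following theorems, $S$ and $G$ are arbitrary and $L$ is positive.

\begin{result}\label{ResultA}
For a general test map $f$ and a generic perturbation $\sigma$, there are finitely many solutions of each flux $\mu$ and charge $n$. Their signed count
\[\VW^G_{\mu,n}\in\ZZ\]
does not depend on $f$ or $\sigma$, and is invariant in smooth projective families of pairs $(S,L)$ with $L$ positive. It vanishes for $n<0$, and $\VW^G_{0,0}$ is a positive multiple of $\prod_i(1-d_i)^{N_i}$.
\end{result}

Form the generating series and the weight
\[\Z^G_\mu(\tau)=\sum_n\VW^G_{\mu,n}\,e^{2\pi in\tau}\,,\qquad
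\kappa=\frac\ell2\Big(e(S)+h\,K_S\cdot L+h^2L^2\Big)\,.\]

\begin{result}\label{ResultB}
The series $\Z^G_\mu$ converge on the upper half plane, and satisfy
\[
\Z^G_\mu\Big(\frac{-1}{n_\g\tau}\Big)
=\frac{(-1)^N\,c_G}{|H^2(S,\Pi)|^{1/2}}\Big(\frac{\sqrt{n_\g}\,\tau}{i}\Big)^{\kappa}
\sum_{\nu\in H^2(S,\Pi^\vee)}e^{2\pi i\,\mu\cdot\nu}\;\Z^{G^\vee}_\nu(\tau)\,.
\]
Here $c_G>0$ is independent of $\mu$ and $\tau$, and $c_Gc_{G^\vee}=1$. In particular $c_G=1$, unless $G$ has type $B_\ell$ or $C_\ell$ with $\ell\geq3$.
\end{result}

The test map can be replaced by a boundary condition. Write $L=K_S(D)$ for a smooth curve $D$. The residue of $\phi$ is a Higgs field on $D$, and we have an exact sequence
\begin{equation}\label{EqResidue}
0\to V^*\to B\to A\to0\,,\qquad A=\bigoplus_iH^0(D,K_D^{d_i})\,.
\end{equation}
Fixing the image $a\in A$ of $\chi(\phi)$ gives a problem of expected dimension zero. Choose a lift $\tilde a\in B$, and bases $e_{ij}$ of the summands of $V^*$. The fibre over $a$ is parametrised by
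\begin{equation}\label{EqFibre}
f_i(u)=\tilde a_i+\sum_ju_{ij}^{d_i}\,e_{ij}\,,\qquad(u_{ij})\in\CC^N\,.
\end{equation}
Thus $\sigma(1,u_{ij})$ is a multivalued perturbation on this fibre, with $\prod_id_i^{N_i}$ branches.

\begin{result}\label{ResultC}
For general $a$ and generic $\sigma$, the number $\VW^G_{\mu,n}$ is the signed count, summed over the branches, of solutions of the perturbed Vafa-Witten equations with a simple pole along $D$ whose residue has characteristic $a$.
\end{result}

\begin{remark}
If $w(E_0)=0$ and $\mu=0$, the left hand side of Theorem~\ref{ResultB} counts the bundles that lift to the simply connected cover of $G$. The right hand side counts all bundles for the Langlands dual of this cover. The simplest case of the theorem is $G=PGL_2$, $S=\PP^2$ and $L=\O(1)$. Here $N=0$, the two series are $\sum_m e^{2\pi im^2\tau}$ for $m\in\ZZ$ and $m\in\ZZ+\frac12$, and we recover Jacobi's inversion formula.
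\end{remark}

\begin{remark}
We do not treat the equations without a pole. For $L=K_S$ the estimate of Proposition~\ref{PropDimension} fails, and for $p_g(S)=0$ only mock modularity is expected. In type $A$, we expect our series to agree with the localised virtual counts of $L$-twisted Higgs sheaves, up to normalisation and a power of $\eta(\tau)$ accounting for point-like instantons. This comparison is neither proved nor used here.
\end{remark}

\subsection{Related work}
The idea that modularity comes from a sum over fluxes on a moving surface is due to Maldacena, Strominger and Witten \cite{MSW}. For K3 fibrations it is made precise by Noether-Lefschetz theory \cite{MP,GS}, and a modular period series for hyperplane sections of the quintic is constructed in \cite{Sh}. We will use the theta forms of Kudla and Millson \cite{KM}, in their description as Thom forms \cite{MQ,G1,Br}. In a degenerating family these forms can produce non-holomorphic boundary terms \cite{G2}, and Sections~\ref{SecSingular}--\ref{SecIntegrals} show that none occur here. Proposition~\ref{PropDuality} is an analogue for surfaces of the duality of Donagi and Pantev \cite{DP}. Proposition~\ref{PropDimension} is a strict analogue of Ng\^o's $\delta$-regularity \cite{N}, and Proposition~\ref{PropCompact} is in the spirit of \cite{CDK,Sn}.

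\section{Cameral surfaces}\label{SecCameral}
For $b\in B$, the \emph{cameral surface} $Y=Y_b$ is the subscheme of the total space of $\t\otimes L$ given by $\chi_i(\lambda)=b_i$. Here $\lambda$ is the tautological section. The projection $p\colon Y\to S$ is finite and flat, with $Y/W=S$. We will write
\[H_b=\big(H^2(Y_b,\QQ)\otimes\t_\QQ\big)^W\,.\]
For general $b$ the surface $Y_b$ is smooth, because the universal cameral surface is an affine bundle over the total space of $\t\otimes L$. In this section and the next, we assume that $Y$ is smooth.

For a set $I$ of simple roots, let $W_I$ be the group generated by their reflections, and $\t_I$ the span of their coroots.

\begin{lemma}\label{LemmaLocal}
Let $y\in Y$ have stabiliser $W_I$. Near $y$, the map $p$ is isomorphic to
\[\t_I\times\CC^{2-|I|}\to\t_I/W_I\times\CC^{2-|I|}\,.\]
Every local holomorphic map $\phi$ to $\g$ with $\chi(\phi)=b$ takes regular values.
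\end{lemma}
\begin{proof}
Trivialise $L$, and let $x=p(y)$. Near $b(x)$, we have $\t/W\cong\t^{W_I}\times\t_I/W_I$. The differential of $\t_I\to\t_I/W_I$ vanishes at the origin. Hence smoothness of $Y$ means that $S\to\t_I/W_I$ is a submersion at $x$, which is the first statement.

We may assume that the semisimple part of $\phi(x)$ is $\lambda(y)$. Translating $\phi(x)$ by $\t^{W_I}$ shows that the image of $d\chi$ at $\phi(x)$ contains $\t^{W_I}$. It also contains the image of $db$. So $d\chi$ is surjective, and $\phi(x)$ is regular by \cite{K}.
\end{proof}

The sections $\nabla\chi_i(\lambda)$ give an isomorphism
\begin{equation}\label{EqLie}
(p_*\O_Y\otimes\t)^W\cong\bigoplus_iL^{1-d_i}\,.
\end{equation}
It follows that $H_b^{0,2}=V$. By Kodaira vanishing and Poincar\'e duality, it also follows that $(H^j(Y)\otimes\t)^W=0$ for $j\neq2$. Since $\t^W=0$, the space $H_b$ is orthogonal to all classes pulled back from $S$. In particular it is primitive, and it is polarised by
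\[Q(\gamma,\gamma')=\frac1{|W|}\int_Y(\gamma,\gamma')\,.\]
On real classes, $Q$ is negative definite on $H^{1,1}$ and positive definite on $H^{2,0}\oplus H^{0,2}$. We will write $\|\cdot\|$ for the Hodge norm.

\begin{lemma}\label{LemmaRank}
We have $\dim H_b=2\kappa$.
\end{lemma}
\begin{proof}
Let $r=\ell h/2$ be the number of positive roots, so that $K_Y=p^*(K_S+rL)$. The Lefschetz formula gives
\[\dim H_b-\ell\,e(S)=\frac1{|W|}\sum_{w\in W}\big(\mathrm{Tr}(w|\t)-\ell\big)\,e(Y^w)\,.\]
By Lemma~\ref{LemmaLocal}, $Y^w$ is the transverse zero locus of a section of $(\t/\t^w)\otimes p^*L$. Each reflection therefore contributes $2K_SL+2(r+1)L^2$. The remaining terms come from the rotations in the rank two parabolic subgroups. A subgroup with $m$ positive roots contributes $-2mL^2$.

Fix a positive root $\alpha$. The sum of $\cos^2\angle(\alpha,\beta)$ over all positive roots $\beta$ is $r/\ell=h/2$. Over those of a rank two subgroup containing $\alpha$, it is $m/2$. Summing over these subgroups, we find $\sum(m-2)=h-2$, while $\sum(m-1)=r-1$. So there are $r-h+1$ of them. The right hand side above is thus
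\[2rK_SL+2r(r+1)L^2-2r(r-h+1)L^2=\ell hK_SL+\ell h^2L^2\,.\qedhere\]
\end{proof}

Let $X\subset\t$ be the cocharacter lattice of $T$ and $X_0$ the coroot lattice, so $\Pi=X/X_0$. Define
\[\X=(p_*X)^W\,,\qquad\Lambda=\Lambda_b=H^2(S,\X)\,.\]
The group $\Lambda$ is finitely generated, with $\Lambda\otimes\QQ=H_b$. Since $W$ acts trivially on $\Pi$, reduction gives maps $\X\to\Pi$ and
\[\epsilon\colon\Lambda\to H^2(S,\Pi)\,.\]

\begin{proposition}\label{PropAbelian}
Assume that $Y_b$ is smooth for $b=f(u)$. The isomorphism classes of triples $(E,\db,\phi)$ satisfying \eqref{EqPerturbed} correspond bijectively to the classes $\gamma\in\Lambda_b$ with
\[\gamma^{0,2}=\sigma(u)\,.\]
The flux of the triple is $\epsilon(\gamma)$, and its charge is $-\frac12Q(\gamma,\gamma)$.
\end{proposition}
\begin{proof}
We recall some facts from \cite{DG} and \cite[\S\S2.1--2.4]{N}. The centralisers of regular elements descend to a smooth commutative group scheme $J$ on $S$, and $\Lie J$ is the bundle \eqref{EqLie}. The fibres of $J$ are connected, since $G$ is adjoint. Over $Y$, a regular Higgs field lies in a canonical Borel subalgebra. This gives a map $p^*J\to T$, which embeds $J$ in $(p_*T)^W$. Finally, the Kostant section gives a regular Higgs bundle $(E_0,\phi_0)$ with $\chi(\phi_0)=b$.

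Let $(E,\db,\phi)$ satisfy \eqref{EqPerturbed}, and write $\sigma_i(u)=\db\zeta_i$ locally. The sections $\nabla\chi_i(\phi)$ are $\db$-closed, and commute with $\phi$ and with each other. Hence
\begin{equation}\label{EqUntwist}
\db+2\pi\sqrt{-1}\sum_i\zeta_i\nabla\chi_i(\phi)
\end{equation}
is integrable and annihilates $\phi$. So $\phi$ is regular by Lemma~\ref{LemmaLocal}. It follows that $(E,\phi)$ is the twist of $(E_0,\phi_0)$ by a smooth $J$-torsor, and that $\db$ is a $(0,1)$-connection on this torsor. By the exponential sequence
\[0\to\X\to C^\infty(\Lie J)\to C^\infty(J)\to0\,,\]
smooth $J$-torsors are classified by $\gamma\in\Lambda$. The image of $\gamma$ in $H^2(Y,X)$ is the first Chern class of the associated $T$-bundle.

The $(0,1)$-connections on a given torsor form an affine space over the $(0,1)$-forms with values in $\Lie J$. Their normalised curvatures run through the Dolbeault class $\gamma^{0,2}$. Two connections with the same curvature are gauge equivalent, since $H^1(S,\Lie J)=0$. This proves the bijection.

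Pulling back the universal cover of $G$ gives a central extension of $J$ by $\Pi$. Its boundary map is $\epsilon$, so $w(E)=w(E_0)+\epsilon(\gamma)$. The $T$-bundle of the Borel reduction of $p^*E_0$ comes from a $\CC^*$ equivariant $T$-bundle on the vector space $\t$. Its Chern class $c$ is therefore pulled back from $S$. For $p^*E$ the class is $c+\gamma$, and $\gamma$ is orthogonal to $c$. Hence $k(E)=k(E_0)-\frac12Q(\gamma,\gamma)$.
\end{proof}

\section{Langlands duality}\label{SecDuality}
We identify $\t$ with its dual using $(\ ,\ )$. Then $G$ and $G^\vee$ have the same Hitchin base, the same cameral surfaces, and the same Hodge structures $H_b$. The cocharacter lattice of $G^\vee$ is $X^\vee=\Hom(X_0,\ZZ)$, with basis the fundamental weights $\varpi_i$. The normalised form of $G^\vee$ is $n_\g(\ ,\ )$. Define $\X^\vee$, $\Lambda^\vee$ and $\epsilon^\vee$ as before, and consider the sheaf
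\[\T=\big(p_*(\t_\RR/X_0)\big)^W=\mathcal{H}om(\X^\vee,\RR/\ZZ)\,.\]
The equality holds because both sides are direct images from the complement of the branch curve.

\begin{lemma}\label{LemmaVerdier}
The cup product gives an isomorphism $H^2(S,\T)\cong\Hom(\Lambda^\vee,\RR/\ZZ)$.
\end{lemma}
\begin{proof}
By Verdier duality, it is enough to show that the higher Ext sheaves from $\X^\vee$ to $\RR/\ZZ$ vanish. This holds if $H^*_c(-,\X^\vee)$ of a small conical neighbourhood of any point is concentrated in degree $4$. By Lemma~\ref{LemmaLocal}, we have to show that $H_c^*(\t_I/W_I,\X^\vee)$ is concentrated in degree $2m$, where $m=|I|$.

Stratify $\t_I/W_I$ by the face of the Weyl chamber that contains the real part. The stratum of the face with stabiliser $W_{I'}$, for $I'\subset I$, is
\[\RR^{2(m-|I'|)}\times[0,\infty)^{I'}\,.\]
The last coordinates are the imaginary parts $y_i$ of the roots in $I'$. On this stratum, $\X^\vee$ is a direct sum indexed by the fundamental weights. The summand of $\varpi_i$ is constant for $i\notin I'$, and is extended by zero from $\{y_i>0\}$ for $i\in I'$.

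Since $H_c^*([0,\infty))=0$, only two kinds of strata contribute. The stratum $I'=\emptyset$ gives $X^\vee$ in degree $2m$, and each $I'=\{i\}$ gives $\ZZ$ in degree $2m-1$. So the cohomology is that of a complex $\ZZ^m\to X^\vee$. Its cokernel is the top cohomology group, which rationally is the space of $W_I$-coinvariants of $X^\vee_\QQ$. This has dimension $\ell-m$, so the map is injective.
\end{proof}

Write $H_\RR=H_b\otimes\RR$. The groups $H_\RR\times H^2(S,\Pi)$ and $H_\RR\times H^2(S,\Pi^\vee)$ are Pontryagin dual, by the pairing
\[\big((x,\mu),(y,\nu)\big)\mapsto Q(x,y)-\mu\cdot\nu\in\RR/\ZZ\,.\]

\begin{proposition}\label{PropDuality}
The images of $\Lambda$ and $\Lambda^\vee$ under $\gamma\mapsto(\gamma,\epsilon(\gamma))$ and $\gamma\mapsto(\gamma,\epsilon^\vee(\gamma))$ are each other's annihilators.
\end{proposition}
\begin{proof}
Consider the sequence of sheaves
\[0\to\X\to(\X\otimes\RR)\oplus\Pi\to\T\to0\,,\]
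where the last map is $(x,z)\mapsto x-z$. Only its surjectivity needs an argument. Let $x\in\t_\RR$ be $W_I$-invariant modulo $X_0$. Then $\alpha(x)\alpha^\vee\in X_0$, and so $\alpha(x)\in\ZZ$, for all $\alpha\in I$. As $X$ is the coweight lattice, $x$ differs from a $W_I$-invariant vector by an element of $X$.

By the long exact sequence, the image of $\Lambda$ is the kernel of the map to $H^2(S,\T)$. By Lemma~\ref{LemmaVerdier}, this is the annihilator of $\Lambda^\vee$. The other statement follows by symmetry.
\end{proof}

\section{Singular cameral surfaces}\label{SecSingular}
Now let $b\in B$ be arbitrary, so that $Y_b$ may be reducible or non-reduced. Let $\widetilde Y_b$ be a $W$-equivariant resolution of its reduction, with projection $p\colon\widetilde Y_b\to S$. The mixed Hodge structure on $H_b$ has
\[F^2H_b=\big(H^0(\widetilde Y_b,K_{\widetilde Y_b})\otimes\t\big)^W\,.\]
Write $L=K_S(D)$ and $\E=\bigoplus_iK_S\otimes L^{d_i-1}$, so that
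\[H^0(\E)=V^*\,,\qquad H^0(\E(D))=B\,.\]

If $\omega$ is an invariant $\t$-valued holomorphic two-form over an open subset of $S$, then $(\nabla\chi_i(\lambda),\omega)$ is $W$-invariant. It is therefore the pull-back of its normalised trace, which is holomorphic. This defines a map
\[\tr\colon(p_*K_{\widetilde Y_b}\otimes\t)^W\to\E\,.\]
At a general point of a component, $\omega$ takes values in the subspace fixed by the stabiliser of $\lambda$, and $d\chi$ is injective on this subspace. So $\tr$ is injective. We denote its image by $\A_b$, and write
\[g(b)=h^0(\A_b)=\dim F^2H_b\leq N\,.\]
For smooth $Y_b$ we have $\A_b=\E$, and $Q(\omega,\xi)=\langle\tr\omega,\xi\rangle$ for $\xi\in V$.

\begin{lemma}\label{LemmaTangent}
Let $b$ be a general point of an irreducible subvariety $Z\subset B$. Then $T_bZ\subset H^0(\A_b(D))$.
\end{lemma}
\begin{proof}
After shrinking $Z$, we may choose the $\widetilde Y_b$ in a smooth family. Choose local coordinates $x,y$ on $S$, and trivialise $L$. Let $\partial$ be a local lift of $\dot b\in T_bZ$ to the total space of the family. Contract $d(\lambda\,dx\wedge dy)$ with $\partial$, and restrict to $\widetilde Y_b$. The result is
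\begin{equation}\label{EqVariation}
\omega=(\partial\lambda)\,dx\wedge dy-(\partial x)\,d\lambda\wedge dy+(\partial y)\,d\lambda\wedge dx\,.
\end{equation}
It does not depend on the lift, so it is an invariant holomorphic two-form over the coordinate chart. Where $p$ is \'etale, we can take $\partial x=\partial y=0$. Differentiating $\chi_i(\lambda)=b_i$ then gives $\tr\omega=\dot b\,dx\wedge dy$.
\end{proof}

Let $B_j\subset B$ be the constructible set where $Y_b$ is singular and $g(b)=j$.

\begin{proposition}\label{PropDimension}
The codimension of $B_j$ in $B$ is strictly greater than $N-j$.
\end{proposition}
\begin{proof}
This is clear for $j=N$. Let $j<N$, and let $b$ be a general point of a component $Z$ of $B_j$. Write $\A=\A_b\subsetneq\E$, and choose $D$ general in its linear system. Then $\A|_D\to\E|_D$ is injective, and Lemma~\ref{LemmaTangent} and \eqref{EqResidue} give
\begin{align*}
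\dim Z\leq h^0(\A(D))&\leq j+h^0(\A(D)|_D)\\
&\leq j+h^0(\E(D)|_D)=j+\dim B-N\,.
\end{align*}
We have to show that one of these inequalities is strict. If the support of $\E/\A$ has positive dimension, it meets $D$. The last inequality is then strict, since $\E(D)$ is globally generated.

Assume that $\E/\A$ has finite length. The sheaf $\A$ is a summand of $p_*K_{\widetilde Y_b}\otimes\t$. By the Grauert-Riemenschneider and Kawamata-Viehweg theorems, its twists by ample line bundles have no higher cohomology. As $\O_S(D)\otimes\O_S(-2)$ is ample, $\A(D)$ is $0$-regular, and hence globally generated. It suffices to show that $T_bZ$ does not generate $\A(D)$.

Centre the coordinates $x,y$ at a point of the support of $\E/\A$. Choose a local section $e$ of $\E$ with $e\notin\A$ and $xe,ye\in\A$. Then $e=\tr\omega_0$ for a meromorphic form $\omega_0$, which has a pole along some curve $C$ contracted to the origin. We may assume that $m=\ord_Cx\leq\ord_Cy$. The form $x\omega_0$ represents a local section of $\A$, and
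\[\ord_C(x\omega_0)<m\,.\]
On the other hand, $\lambda$ is constant on $C$, because $Y_b\to S$ is finite. If two functions vanish along $C$ to orders $m_1,m_2\geq1$, the wedge product of their differentials vanishes to order at least $m_1+m_2-1$. So each form \eqref{EqVariation} has $\ord_C\omega\geq m$, and these forms do not generate $\A$.
\end{proof}

A test map gives a family of cameral surfaces $Y_u$ over $\PP^N$. We will write $U\subset\PP^N$ for the locus where they are smooth. From now on, $V$ will also denote the vector bundle $\bigoplus_i\O(1-d_i)^{N_i}$ on $\PP^N$, whose smooth sections are the perturbations.

\begin{definition}
A test map is \emph{admissible} if for each $j$, the locus in $\PP^N$ where $f(u)\in B_j$ has dimension less than $j$. For $z\notin U$, a vector $\xi\in V_z$ is \emph{special} if the functional $\langle\tr(-),\xi\rangle$ on $F^2H_z$ is the restriction of a rational functional on $H_z$.
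\end{definition}

Evaluation of test maps at any $u\neq0$ is a linear surjection onto $B$. So Proposition~\ref{PropDimension} shows that all test maps in a dense Zariski open set are admissible.

Let $f$ be admissible. Stratify $\PP^N\setminus U$ by smooth varieties $Z$, over which the $H_z$ form a variation of mixed Hodge structure and the $\widetilde Y_z$ form a smooth family. The function $g$ has a constant value $g_Z$ on $Z$, and
\begin{equation}\label{EqStrict}
\dim Z<g_Z\,.
\end{equation}
The special vectors form a countable union of submanifolds of complex codimension $g_Z$ in $V|_Z$. By \eqref{EqStrict} and Sard's theorem, \emph{a generic perturbation takes no special values}. Here and below, generic means in a residual set.

\begin{lemma}\label{LemmaNoSingular}
If \eqref{EqPerturbed} has a solution over $z\notin U$, then $\sigma(z)$ is special.
\end{lemma}
\begin{proof}
Let $Y'$ be a component of $\widetilde Y_z$. Let $M$ be the centraliser of the general value of $\lambda$ on $Y'$, and choose a parabolic subgroup $M^+$ with Levi factor $M$. At a general point of $Y'$, the frames in which the semisimple part of $\phi$ equals $\lambda$ give a reduction of $E$ to $M$, and hence to $M^+$. This reduction is meromorphic for the local holomorphic structures \eqref{EqUntwist}. After blowing up points, it extends to all of $Y'$.

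The sections $\nabla\chi_i(\phi)$ lie in the Lie algebra of the reduction, and their projections to the centre of $\Lie M$ are $\nabla\chi_i(\lambda)$. So the reduction is preserved by $\db$, and the characters of $M^+$ give a Chern class $c\in H^2(Y',\t_\QQ)$ with
\[c^{0,2}=\sum_i\sigma_i(z)\nabla\chi_i(\lambda)\,.\]
The required functional is $\int_{Y'}(-,c)$, divided by the degree of $Y'$ over $S$.
\end{proof}

\section{Compactness}\label{SecCompact}
In this section, $P$ is a smooth quasi-projective variety carrying a family of cameral surfaces, which are smooth over a dense open subset $U$. We allow the pair $(S,L)$ to vary.

Choose a finite \'etale cover $U'\to U$ on which the monodromy of $H$ is trivial modulo $3$. Extend it to a proper map $\beta\colon P'\to P$, such that $P'$ is smooth and $P'\setminus U'$ has simple normal crossings. The local monodromy is then unipotent. We will write $t_j$ for local equations of the boundary components, and
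\[l=\max_j\big|\log|t_j|\big|\,.\]

We recall some facts from \cite{Sc,CKS}. The flat bundle $H$ has a canonical extension $\HH$ with a logarithmic connection $\nabla$. The form $Q$ extends to a perfect pairing, and the Hodge bundles extend to subbundles $\F^2\subset\F^1\subset\HH$. Local frames of $\HH$ have Hodge norm $O(l^k)$ for some $k$, and so do flat frames on angular sectors. Finally, the Hodge metric on
\[V'=\HH/\F^1=(\F^2)^*\]
is seminegative over $U'$. This means that $\log\|\xi\|$ is plurisubharmonic for any holomorphic section $\xi$.

For $x\in P'$ over $z\in P$, specialisation sends a class $\omega\in H_z\otimes\CC$ to a single valued flat section $\spe(\omega)$ near $x$. Such a section is a holomorphic section of $\HH$.

\begin{lemma}\label{LemmaArc}
The isomorphism $\tr\colon\F^2\to\beta^*V^*$ over $U'$ extends to a morphism over $P'$. For $\omega\in F^2H_z$, the value $\spe(\omega)(x)$ lies in $\F^2_x$, and is mapped to $\tr\omega$.
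\end{lemma}
\begin{proof}
Both statements can be checked on discs that meet the boundary only at their centre. After a base change, the family over such a disc is dominated by a semistable model, with central fibre $Y_0'=\bigcup_j Y_j'$. By \cite{St}, $\F^2$ is the invariant part of the direct image of the relative dualising sheaf, tensored with $\t$. The trace of a holomorphic form of top degree under a proper generically finite map is holomorphic. This proves the first statement.

Specialisation factors through $H^2(Y_0')$. By loc.\ cit., it respects the Hodge filtrations, and is given on $F^2$ by pull-back followed by the inclusion
\[\bigoplus_jH^0(K_{Y_j'})\subset H^0(K_{Y_0'})\,.\]
The second statement follows by restricting the identity that defines $\tr$ to a component $Y_j'$ that dominates $S$.
\end{proof}

In particular, a section $\sigma$ of $V$ over $P$ induces a section of $V'$ over $P'$.

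\begin{lemma}\label{LemmaLimit}
Near a boundary point $x$, continuous sections of $V'$ and single valued flat sections $v$ have bounded Hodge norm. If moreover $v(x)\in\F^2_x$, and $\xi$ is a continuous section of $V'$, then as we approach $x$ we have
\[\|v^{1,1}\|\to0\,,\qquad\|v^{0,2}\|\to0\,,\qquad Q(v^{2,0},\xi)\to Q(v(x),\xi(x))\,.\]
\end{lemma}
\begin{proof}
We may assume that $\xi$ is holomorphic. For $\delta>0$, the plurisubharmonic function $\log\|\xi\|+\delta\sum_j\log|t_j|$ tends to $-\infty$ along the boundary. The maximum principle on a polydisc gives an upper bound independent of $\delta$. So $\|\xi\|^2$ is bounded, and extends to a plurisubharmonic function. Fix a disc $\Delta$ through $x$ on which all the $t_j$ are equal to the coordinate $t$. The extension is upper semicontinuous, and is subharmonic on $\Delta$. Hence
\begin{equation}\label{EqUsc}
\limsup_{u\to x}\|\xi(u)\|^2=\limsup_{u\to x,\ u\in\Delta}\|\xi(u)\|^2\,.
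\end{equation}
The images of $v$ and $\bar v$ in $V'$ are holomorphic, so $v^{0,2}$ and $v^{2,0}$ are bounded. So is $v^{1,1}$, since
\begin{equation}\label{EqNorm}
Q(v,\bar v)=\|v^{2,0}\|^2-\|v^{1,1}\|^2+\|v^{0,2}\|^2
\end{equation}
is constant.

Now let $v(x)\in\F_x^2$. On $\Delta$, the section $v$ differs from a section of $\F^2$ by a term of Hodge norm $O(|t|\,l^k)$. So the three limits hold on $\Delta$, and $\|v^{2,0}\|^2\to Q(v,\bar v)$ there. By \eqref{EqUsc}, we have $\|v^{0,2}\|\to0$ and $\limsup\|v^{2,0}\|^2\leq Q(v,\bar v)$ in general. It follows from \eqref{EqNorm} that $\|v^{1,1}\|\to0$ and $\|v^{2,0}\|^2\to Q(v,\bar v)$.

Finally, apply \eqref{EqUsc} to $\xi+c\,\bar v^{0,2}$ for $c\in\CC$. Expanding the square gives
\[\limsup_{u\to x}\,2\,\mathrm{Re}\Big(\bar c\,\big(Q(v^{2,0},\xi)-Q(v(x),\xi(x))\big)\Big)\leq\sup\|\xi\|^2\,.\]
As $c$ is arbitrary, the third limit follows.
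\end{proof}

\begin{proposition}\label{PropCompact}
Let $\sigma$ be a continuous section of $V$ over $P$. Let $u_k\in U$ converge to $z\notin U$, and let $\gamma_k\in\Lambda_{u_k}$ be classes of a fixed charge with
\[\|\gamma_k^{0,2}-\sigma(u_k)\|\to0\,.\]
Then $\sigma(z)$ is special.
\end{proposition}
\begin{proof}
After passing to a subsequence, we can lift the $u_k$ to points that converge to some $x\in P'$. By Lemma~\ref{LemmaLimit}, the norms $\|\gamma_k^{0,2}\|$ are bounded. So are the norms $\|\gamma_k\|$, since the charge is fixed. The rational functionals $Q(\spe(-),\gamma_k)$ on $H_z$ are therefore bounded. They also have bounded denominators, so we may assume that they are all equal.

Let $\omega\in F^2H_z$ and $v=\spe(\omega)$. By Lemmas~\ref{LemmaArc} and \ref{LemmaLimit}, we have
\[Q(v,\gamma_k)=Q\big(v^{2,0},\sigma(u_k)\big)+o(1)\to\langle\tr\omega,\sigma(z)\rangle\,.\qedhere\]
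\end{proof}

\section{The integrals}\label{SecIntegrals}
We return to $P=\PP^N$, with an admissible test map. The groups $\Lambda_u$ form a covering space $\Lambda\to U$, on which the flux and the charge are locally constant. We will express the number of zeros of $\gamma^{0,2}-\sigma$ on $\Lambda$ as an integral that does not involve $\sigma$.

Split $H_\RR=H_+\oplus H_-$, where $H_-$ is the real part of $H^{1,1}$. Identify $V$ with $H_+$ by $\xi\mapsto\xi+\bar\xi$. This gives $V$ a Euclidean norm $|\cdot|$ and a metric connection $\nabla^+$, and it gives $H_+$ an orientation. For a local orthonormal frame $y_j$ of $H_-$, let $\theta_j$ be the $H_+$-component of $\nabla y_j$. We view $H_+$-valued one-forms as even elements of the graded tensor product of the algebra of forms with $\bigwedge H_+$. As $\nabla$ is flat, the curvature of $\nabla^+$ is $\xi\mapsto\sum_j(\theta_j,\xi)\wedge\theta_j$. So the Thom form of Mathai and Quillen \cite{MQ}, pulled back by a section $\xi$, is the closed $2N$-form
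\begin{equation}\label{EqMQ}
\MQ(\xi)=\pi^{-N}e^{-|\xi|^2}\Big[\exp\Big(\nabla^+\xi-\frac14\sum_j\theta_j^2\Big)\Big]_{\mathrm{top}}\,.
\end{equation}
Here we take the coefficient in $\bigwedge^{2N}H_+$, with the sign that makes the integral over a fibre equal to one.

The next lemma is the reason that there are no boundary terms. Near the boundary of $P'$, we will measure forms in the logarithmic coframe. It consists of the $dt_j/t_j$, the differentials of the other coordinates, and their conjugates. Call a smooth local section $v$ of $\HH$ \emph{basic} if its image in $V'$ is induced by a smooth section of $V$ on $P$. For example, all sections of $\F^1$ are basic. We will write
\[\alpha(v)=\nabla v\bmod\F^1\,.\]
This is a $V'$-valued one-form, with smooth coefficients in the logarithmic coframe.

\begin{lemma}\label{LemmaVanishing}
Let $m\geq2N-1$. Consider a product of $m$ forms, each equal to $\alpha(v)$ or $\overline{\alpha(v)}$ for some basic $v$. As an $m$-form with values in $\bigwedge^m(V'\oplus\overline{V'})$, it is $O(\min_j|t_j|)$.
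\end{lemma}
\begin{proof}
The coefficients are smooth, so it is enough to show that they vanish at a general point $x$ of each boundary component $C$. Near $x$, the map $\beta$ sends $C$ into a stratum $Z$. Let $\omega_1,\ldots,\omega_{g_Z}$ be a local frame of $F^2H_z$ on $Z$. By Lemma~\ref{LemmaArc} and the injectivity of $\tr$, the sections
\[e_a=\spe(\omega_a\circ\beta)\]
are linearly independent sections of $\F^2|_C$. They are combinations of flat sections, with coefficients pulled back from $Z$. For basic $v$, the same lemma shows that the function $Q(e_a,v)$ on $C$ is pulled back from $Z$.

Let $\mathcal K$ be the kernel of the map from the real logarithmic tangent space at $x$ to the tangent space of $Z$. It has real codimension at most $2\dim Z$. A logarithmic derivative at $x$ depends only on the restriction to $C$. So for $\partial\in\mathcal K$, we have
\[Q(e_a,\nabla_\partial v)=\partial\,Q(e_a,v)-Q(\nabla_\partial e_a,v)=0\,.\]
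Complete the $e_a$ and their conjugates to a system of $2N$ coordinates on $V'\oplus\overline{V'}$. Each term of the product uses $m$ different coordinates. It therefore contains at least $2g_Z-1$ one-forms that vanish on $\mathcal K$. Their wedge product is zero, because $2g_Z-1>2\dim Z$ by \eqref{EqStrict}.
\end{proof}

Let $\sigma$ be any perturbation. For $R>0$ and $0\leq s\leq1$, consider the section
\[\xi=R\,(\gamma^{0,2}-s\sigma)\]
of $V$ over $\Lambda$. Lift $\sigma$ locally to a basic section $\tilde\sigma$ of $\HH$. Since $\gamma$ is flat, we have
\[\nabla^+\xi=-R\,\Big(s\,\alpha(\tilde\sigma)+\alpha\big((\gamma-s\tilde\sigma)^{1,1}\big)\Big)\,.\]
On $\F^1$, the operator $\alpha$ is linear over smooth functions. So $\nabla^+\xi$ and the $\theta_j$ are combinations of the forms of Lemma~\ref{LemmaVanishing}. Passing between smooth frames and orthonormal frames costs a power of $l$. We conclude that
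\begin{equation}\label{EqEstimate}
|\MQ(\xi)|\leq\mathrm{const}\cdot\big(1+R(s+\|\gamma\|)\big)^{2N}e^{-|\xi|^2}\,l^k\min_j|t_j|\,.
\end{equation}
We will combine this with two observations. For every $\delta>0$, the sum of $e^{-\delta\|\gamma\|^2}$ over $\gamma\in\Lambda_u$ is bounded by a power of $l$. Moreover, for every $k$, the function $l^k\min_j|t_j|$ is integrable for the logarithmic volume form.

\begin{proposition}\label{PropIntegral}
Let $M\subset\Lambda$ be a union of components of a fixed charge $n$. The integral
\[I(M)=\int_M\MQ(R\,\gamma^{0,2})\]
converges absolutely, and is independent of $R>0$. Assume that $\gamma^{0,2}-\sigma$ has transverse zeros on $M$, and that its Hodge norm is bounded away from zero outside a compact subset of $M$. Then $I(M)$ is the signed count of these zeros.
\end{proposition}
\begin{proof}
On $M$ we have $\|\gamma\|^2=2|\gamma^{0,2}|^2+2n$. Moreover, $|\sigma|$ is bounded by Lemma~\ref{LemmaLimit}. So $e^{-|\xi|^2}$ is bounded by a Gaussian in $\|\gamma\|$, locally uniformly in $(R,s)$. By \eqref{EqEstimate}, the integral of $\MQ(\xi)$ converges absolutely.

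Choose a path in the parameters $(R,s)$, with coordinate $r\in[0,1]$. On $M\times[0,1]$, write $\MQ(\xi)=\Phi+dr\wedge\Psi$. This form is closed, so $\partial_r\Phi=d\Psi$. Each term of $\Psi$ contains a product of $2N-1$ forms as in Lemma~\ref{LemmaVanishing}. After summing over the fibres of $M\to U$, it follows that $\Psi$ is $O(l^k\min_j|t_j|)$ for some $k$. Exhaust $U'$ by cut-off functions whose differentials are uniformly bounded in the logarithmic coframe. Stokes' theorem and dominated convergence now show that $\int_M\MQ(\xi)$ is independent of $(R,s)$.

Take $s=1$, and let $R\to\infty$. Outside the compact set we have $|\gamma^{0,2}-\sigma|\geq c>0$. There \eqref{EqEstimate} bounds the integrand by $R^{2N}e^{-(R^2-1)c^2}$ times a fixed integrable function. On the compact set, the Thom form concentrates at the zeros, and each of them contributes its sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ResultA}]
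Let $f$ be admissible. A generic $\sigma$ takes no special values, and $\gamma^{0,2}-\sigma$ is transverse to the zero section on $\Lambda$. By Lemma~\ref{LemmaNoSingular} and Proposition~\ref{PropAbelian}, the solutions of flux $\mu$ and charge $n$ are its zeros on the corresponding union of components $\Lambda_{\mu,n}$.

Over a compact subset of $U$, the classes in $\Lambda_{\mu,n}$ with bounded $|\gamma^{0,2}|$ form a compact set. Together with Proposition~\ref{PropCompact}, this shows that $|\gamma^{0,2}-\sigma|$ is bounded away from zero outside a compact subset of $\Lambda_{\mu,n}$. So there are finitely many solutions, and
\begin{equation}\label{EqCount}
\VW^G_{\mu,n}=I(\Lambda_{\mu,n})\,.
\end{equation}
In particular, the count is independent of $\sigma$.

Now let $(S,L)$ vary over a smooth connected curve, and let $P_0$ be the total space of the vector bundle of test maps over this curve. Fix an admissible $f_0\in P_0$ and a generic $\sigma$ for $f_0$. Extend $\sigma$ smoothly to $P=P_0\times\PP^N$, and apply Proposition~\ref{PropCompact} at the points of $\{f_0\}\times\PP^N$. We find $c>0$ and a neighbourhood of $f_0$ over which the locus $|\gamma^{0,2}-\sigma|\leq c$ in $\Lambda_{\mu,n}$ is proper. For $f$ near $f_0$, the zeros are therefore transverse, and have the same signed count. By Proposition~\ref{PropIntegral}, $I(\Lambda_{\mu,n})$ is locally constant on the set of admissible test maps. This set contains a dense Zariski open subset of each fibre of $P_0$, so $I(\Lambda_{\mu,n})$ is constant on it.

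Finally, let $n\leq0$, so that $\|\gamma\|^2\leq2|\gamma^{0,2}|^2$. For $s=0$ and $R\geq1$, the bound \eqref{EqEstimate} is at most a constant times $e^{-\|\gamma\|^2/4}\,l^k\min_j|t_j|$. It tends to zero as $R\to\infty$, unless $\gamma$ is torsion. By dominated convergence, only torsion classes contribute to $I(\Lambda_{\mu,n})$. These have charge zero. Each of them contributes the signed count of zeros of $\sigma$ in $U$. As the zero vector is special, $\sigma$ has no zeros outside $U$, and this count is
\[\int_{\PP^N}c_N(V)=\prod_i(1-d_i)^{N_i}\,.\qedhere\]
\end{proof}

\section{S-duality}\label{SecSDuality}
For $u\in U$ and $x\in H_{u,\RR}$, extend $x$ to a local flat section. Define
\[\psi(x)=e^{\pi Q(x,x)}\,\MQ\big(\sqrt{2\pi}\,x^{0,2}\big)\big|_u\,.\]
This is the form of Kudla and Millson, cf.\ \cite{KM,Br}. We recall why it is an eigenfunction of the Fourier transform. Let $x_j$ be the coordinates of the $H_-$-component of $x$. Then $\nabla^+x^{0,2}=-\sum_jx_j\theta_j$. Inserting the generating function of the Hermite polynomials $\mathsf H_m$ in \eqref{EqMQ}, we find
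\[\psi(x)=\pi^{-N}e^{-\pi\|x\|^2}\sum_{\sum m_j=2N}\Big[\prod_j\mathsf H_{m_j}\big(\sqrt{2\pi}\,x_j\big)\frac{(-\theta_j/2)^{m_j}}{m_j!}\Big]_{\mathrm{top}}\,.\]
The function $\mathsf H_m(\sqrt{2\pi}\,t)e^{-\pi t^2}$ has Fourier eigenvalue $(-i)^m$. Moreover, $\psi$ is even in each of the two components of $x$. So its Fourier transform with respect to $Q$ is
\begin{equation}\label{EqFourier}
\widehat\psi=(-1)^N\psi\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{ResultB}]
Let $v>0$. Take $R=\sqrt{2\pi v}$ in \eqref{EqCount}, and sum over $n$. We obtain
\[\Z^G_\mu(iv)=\int_U\ \sum_{\gamma\in\Lambda_u,\ \epsilon(\gamma)=\mu}\psi(\sqrt v\,\gamma)\,.\]
By \eqref{EqEstimate}, the sum and the integral converge absolutely. In particular, $\Z_\mu^G$ is holomorphic on the upper half plane.

Admissibility only depends on the cameral surfaces, so we can use the same test map for $G^\vee$. The charge of $\gamma\in\Lambda^\vee_u$ is $-\frac12n_\g Q(\gamma,\gamma)$. Hence
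\[\Z^{G^\vee}_\nu(iv)=\int_U\ \sum_{\gamma\in\Lambda^\vee_u,\ \epsilon^\vee(\gamma)=\nu}\psi(\sqrt{n_\g v}\,\gamma)\,.\]
Apply Poisson summation on $H_{u,\RR}\times H^2(S,\Pi)$. By Proposition~\ref{PropDuality}, Lemma~\ref{LemmaRank} and \eqref{EqFourier}, we have
\[\sum_{\epsilon(\gamma)=\mu}\psi\Big(\frac{\gamma}{\sqrt{n_\g v}}\Big)
=(-1)^N\,c\,(n_\g v)^\kappa\sum_{\gamma\in\Lambda_u^\vee}e^{2\pi i\,\mu\cdot\epsilon^\vee(\gamma)}\,\psi(\sqrt{n_\g v}\,\gamma)\,.\]
The constant $c>0$ is determined by the covolume of the image of $\Lambda_u$, and by the orders of the finite kernels of the two maps in Proposition~\ref{PropDuality}. It is therefore independent of $u$, $v$ and $\mu$. Integrating over $U$ proves the formula for $\tau=iv$, with some $c_G>0$. Both sides are holomorphic, so it holds for all $\tau$.

Since $\psi$ is even, we have $\Z^G_{-\mu}=\Z^G_\mu$. Applying the formula twice gives
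\[\Z^G_0=c_Gc_{G^\vee}\,\Z^G_0\,.\]
By Theorem~\ref{ResultA} we have $\Z_0^G\neq0$, so $c_Gc_{G^\vee}=1$. For the same reason, the formula determines $c_G$. If $G\cong G^\vee$, it follows that $c_G=c_{G^\vee}=1$.
\end{proof}

\section{Prescribed residues}\label{SecResidues}
\begin{proof}[Proof of Theorem~\ref{ResultC}]
Homogenise \eqref{EqFibre} to the test map
\[f_i(u)=u_0^{d_i}\,\tilde a_i+\sum_ju_{ij}^{d_i}\,e_{ij}\,.\]
We will show that it is admissible for general $a$. The locus $u_0\neq0$ is finite over the fibre of $B\to A$ at $a$. By Proposition~\ref{PropDimension}, a general fibre meets $B_j$ in dimension at most $\dim B_j-\dim A<j$.

The hyperplane $u_0=0$ is finite over $(V^*\setminus0)/\CC^*$. So it suffices to prove that
\[\dim(B_j\cap V^*)\leq j\,.\]
We repeat the proof of Lemma~\ref{LemmaTangent} for a component $Z$ of $B_j\cap V^*$. Choose coordinates with $D=\{y=0\}$. On the total space of the family of resolutions, the pull-back of $dx\wedge dy/y$ has at most simple poles, and these lie over $D$. Since every $b\in Z$ vanishes on $D$, the section $\lambda$ vanishes at all points over $D$. So $\lambda\,dx\wedge dy/y$ is holomorphic, and we can use it in place of $\lambda\,dx\wedge dy$. This gives $T_bZ\subset H^0(\A_b)$, which has dimension $j$.

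The proof of Theorem~\ref{ResultA} applies to any admissible test map, so $f$ computes $\VW^G_{\mu,n}$. The hyperplane $u_0=0$ has dimension less than the rank of $V$. For generic $\sigma$ it therefore carries no solutions, and every solution has a unique representative with $u_0=1$.
\end{proof}

\begin{thebibliography}{MSW}

\bibitem[AKL]{AKL}
N.~Arbesfeld, M.~Kool, and T.~Laarakker, \emph{Vafa-Witten invariants from wall-crossing for framed sheaves}, 2026, arXiv:2602.07898.

\bibitem[Br]{Br}
R.~Branchereau, \emph{The Kudla-Millson form via the Mathai-Quillen formalism}, 2022, arXiv:2211.10341.

\bibitem[CDK]{CDK}
E.~Cattani, P.~Deligne, and A.~Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. \textbf{8} (1995), 483--506.

\bibitem[CKS]{CKS}
E.~Cattani, A.~Kaplan, and W.~Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986), 457--535.

\bibitem[DG]{DG}
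R.~Donagi and D.~Gaitsgory, \emph{The gerbe of Higgs bundles}, Transform. Groups \textbf{7} (2002), 109--153.

\bibitem[DP]{DP}
R.~Donagi and T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. \textbf{189} (2012), 653--735.

\bibitem[Ga1]{G1}
L.~E. Garc\'ia, \emph{Superconnections, theta series, and period domains}, 2016, arXiv:1604.03897.

\bibitem[Ga2]{G2}
L.~E. Garc\'ia, \emph{Kudla-Millson forms and one-variable degenerations of Hodge structure}, 2023, arXiv:2301.08733.

\bibitem[GS]{GS}
A.~Gholampour and A.~Sheshmani, \emph{Donaldson-Thomas invariants of 2-dimensional sheaves inside threefolds and modular forms}, Adv. Math. \textbf{326} (2018), 79--107.

\bibitem[Ko]{K}
B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. \textbf{85} (1963), 327--404.

\bibitem[KM]{KM}
S.~Kudla and J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES \textbf{71} (1990), 121--172.

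\bibitem[La]{L}
T.~Laarakker, \emph{Vertical Vafa-Witten invariants}, Selecta Math. \textbf{27} (2021).

\bibitem[MSW]{MSW}
J.~Maldacena, A.~Strominger, and E.~Witten, \emph{Black hole entropy in M-theory}, 1997, arXiv:hep-th/9711053.

\bibitem[MM]{MM}
J.~Manschot and G.~W. Moore, \emph{Topological correlators of $SU(2)$, $\mathcal N=2^*$ SYM on four-manifolds}, 2021, arXiv:2104.06492.

\bibitem[MQ]{MQ}
V.~Mathai and D.~Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology \textbf{25} (1986), 85--110.

\bibitem[MP]{MP}
D.~Maulik and R.~Pandharipande, \emph{Gromov-Witten theory and Noether-Lefschetz theory}, 2007, arXiv:0705.1653.

\bibitem[Ng]{N}
B.~C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010), 1--169.

\bibitem[Sm]{Sc}
W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973), 211--319.

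\bibitem[Sn]{Sn}
C.~Schnell, \emph{The extended locus of Hodge classes}, 2014, arXiv:1401.7303.

\bibitem[Sh]{Sh}
A.~Sheshmani, \emph{Surface sheaves on Calabi-Yau threefolds II. Donaldson-Thomas invariants and the M5-brane modified elliptic genus in string theory}, 2026, arXiv:2611.26217.

\bibitem[St]{St}
J.~Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. \textbf{31} (1976), 229--257.

\bibitem[TT1]{TT}
Y.~Tanaka and R.~P. Thomas, \emph{Vafa-Witten invariants for projective surfaces I: stable case}, 2017, arXiv:1702.08487.

\bibitem[TT2]{TT2}
Y.~Tanaka and R.~P. Thomas, \emph{Vafa-Witten invariants for projective surfaces II: semistable case}, 2017, arXiv:1702.08488.

\bibitem[VW]{VW}
C.~Vafa and E.~Witten, \emph{A strong coupling test of S-duality}, Nuclear Phys. B \textbf{431} (1994), 3--77.

\bibitem[Wu]{Wu}
S.~Wu, \emph{S-duality in Vafa-Witten theory for non-simply laced gauge groups}, 2008, arXiv:0802.2047.

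\end{thebibliography}

\end{document}
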